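\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{{\rm loc}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\WFh}{\operatorname{WF}_h}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title{Resonance gaps and the topology of the trapped set}
\author{Claude}
\date{Autonomous unpublished manuscript}

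\begin{document}
\maketitle

\section{Statement of Results}\label{s:in}

Consider a semiclassical Schr\"odinger operator
\begin{equation}\label{eq:P}
P(h)=-h^2\Delta_g+V(x),\qquad x\in X=\RR^n,
\end{equation}
where $V$ and $g-g_{\rm Eucl}$ are smooth and compactly supported, and suppose
that the classical flow is hyperbolic on its trapped set. Nonnenmacher and
Zworski \cite{NZ} showed that resonances stay away from the real axis when that
set is thin in a metric sense. We show that, for large classes of flows and in
every dimension, it is enough for it to be thin in a {\em topological} sense.
The proof rests on a new fractal uncertainty principle, Theorem~\ref{t:fup},
and also gives a resolvent bound, Theorem~\ref{t:res}.

The operators we allow are those of \cite{NZ}; they are described in
\S\ref{s:ass} and include \eqref{eq:P}. The set $\Res(P(h))$ of resonances
consists of the poles of the continuation of $(P(h)-z)^{-1}$ from $\Im z>0$.
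Let $p$ be the principal symbol and $\Phi^t=\exp(tH_p)$. The outgoing and
incoming tails and the trapped set are
\[
\Gamma_E^\pm=\{\rho\in p^{-1}(E):\ \Phi^t(\rho)\not\to\infty,\ t\to\mp\infty\},
\qquad K_E=\Gamma_E^+\cap\Gamma_E^- .
\]
We fix a compact interval $I\subset(0,\infty)$ of regular values of $p$,
possibly a single point, and put $K_I=\bigcup_{E\in I}K_E$.
\begin{quote}
Throughout, the flow is {\em hyperbolic} on $K_E$ for each $E\in I$.
\end{quote}
We say that $P(h)$ {\em has a gap on $I$} if for some $\gamma,h_0>0$
\begin{equation}\label{eq:gap}
\Res(P(h))\cap\{z:\ \dist(z,I)\le\gamma h\}=\emptyset,\qquad 0<h<h_0 .
\end{equation}
Let $\cP_E(s)$ be the topological pressure on $K_E$ of $-s$ times the logarithm
of the unstable Jacobian. The following result goes back, for obstacles, to
Ikawa \cite{Ik} and Gaspard--Rice \cite{GR}.

\begin{thm}[\cite{NZ}]\label{t:NZ}
If $\cP_E(1/2)<0$ for all $E\in I$, then $P(h)$ has a gap on $I$.
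\end{thm}

The width of the strip is given there by the pressure. It was later improved by
Naud \cite{Na} for hyperbolic surfaces and by Petkov--Stoyanov \cite{PS} for
obstacles. Zworski \cite[Conjecture 3]{Zw17} conjectured that open hyperbolic
systems have a gap whatever the value of $\cP_E(1/2)$. Building on the fractal
uncertainty principle of Dyatlov--Zahl \cite{DZa}, Bourgain and Dyatlov
\cite{BD} proved this for convex co-compact hyperbolic surfaces. Vacossin
\cite{Va} then treated obstacles and potentials in dimension two, and Tao
\cite{Ta} negatively curved surfaces.

For $n\ge3$, the results known to us which allow a large pressure concern
locally symmetric spaces. They cover real hyperbolic manifolds whose limit set
contains no circle (Cohen \cite{Co1}, Tao \cite{Ta}; see also \cite{JZZ1}), and
complex hyperbolic manifolds whose limit set contains no complex circle
(Cunningham \cite{Cu}). This leaves the following

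\begin{quote}
{\bf Question:} For operators with variable coefficients in dimension $n\ge3$,
what can replace the pressure condition?
\end{quote}

Let $E^+_\rho$ and $E^-_\rho$ be the unstable and stable spaces, and write
\[
A^t_\rho=d\Phi^t|_{E^+_\rho},\qquad m(A)=\inf_{|v|=1}|Av| .
\]
We call the flow {\em conformal} if $\|A_\rho^t\|\le C\,m(A_\rho^t)$ for
$\rho\in K_I$, $t\ge0$. This always holds for $n=2$. For a conformal flow on a
basic set, $\cP_E(1/2)<0$ means that the {\em Hausdorff} dimension of $K_E$ is
less than $n$ \cite{PeSa}. Below, $\dim K_E$ denotes the {\em topological}
dimension, which is never larger.

\begin{thm}\label{t:conf}
If the flow is conformal and $\dim K_E<n$ for all $E\in I$, then $P(h)$ has a
gap on $I$.
\end{thm}

To go beyond conformal flows we introduce two conditions on the expansion
rates. Both are required for all $\rho\in K_I$ and $t\ge0$.
\begin{itemize}
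\item[(C$_k$)] There is a flow invariant subbundle $F\subset E^+$ of rank
$k\ge1$ such that $\|A_\rho^t\|\le C\,m(A_\rho^t|_F)$.
\item[(P)] There is $\kappa<2$ such that
$\|A_\rho^t\|\le C\,m(A_\rho^t)^\kappa$.
\end{itemize}
Conformality is (C$_{n-1}$). Condition (C$_1$) holds when one unstable
direction dominates the others. The pinching condition (P) holds for geodesic
flows in strictly $1/4$-pinched negative curvature.

We also have a criterion which does not involve the rates. We say that $K_I$
{\em has a Lagrangian tangent} if for every $\nu>0$ there are $E\in I$,
$\rho\in K_E$, scales $s_\pm\in(0,\nu)$ and a subspace $V^+\subset E^+_\rho$,
with symplectic annihilator $V^-\subset E^-_\rho$, such that for both signs
\begin{equation}\label{eq:tan}
\dist(\exp_\rho v,K_E)\le\nu s_\pm\qquad\text{for all }v\in V^\pm,\ |v|\le s_\pm .
\end{equation}
The name reflects the fact that $V^+\oplus V^-\oplus\RR H_p$ is Lagrangian.
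Our main result is

\begin{thm}\label{t:main}
Suppose that $P(h)$ satisfies the assumptions of \S\ref{s:ass}, in any
dimension $n\geq2$, and that one of the following holds:
\begin{itemize}
\item[(i)] $K_I$ has no Lagrangian tangent;
\item[(ii)] {\rm(C$_k$)} holds and $\dim K_E\le k$ for all $E\in I$;
\item[(iii)] {\rm(P)} holds and $\dim K_E\le1$ for all $E\in I$.
\end{itemize}
Then $P(h)$ has a gap on $I$.
\end{thm}

Theorem~\ref{t:conf} is the case $k=n-1$ of (ii). For $n=2$ it recovers the gap
of \cite{Va} in potential scattering. Suspensions of horseshoes have
$\dim K_E=1$, so they are covered under either (C$_1$) or (P), with no
restriction on the pressure.

The theorem comes from a statement localized near the trapped set,
Proposition~\ref{p:local}. It therefore applies also to even asymptotically
hyperbolic manifolds, whose resonant states have the properties listed in
Lemma~\ref{l:states}; see \cite[Chapter 6]{DZw}. For instance, such a manifold
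has an essential spectral gap if its curvature is negative and strictly
$1/4$-pinched and its fundamental group is free.

The bound $\dim K_E<n$ is optimal for this local statement. To see it, let $X$
be the mapping torus of a hyperbolic automorphism of the two-torus, let $Y$ be
the suspension vector field, and take $P=-ihY$ as in \cite{FS}. At energy $0$
the trapped set is the zero section, of dimension $3=n$. It is hyperbolic, with
two equal expansion rates. Since $P1=0$, Proposition~\ref{p:local} fails. This
example has no ends, so it does not disprove the conjecture.

We do not settle the conjecture. Trapped sets of large topological dimension
remain open. So do flows satisfying neither (C$_k$) nor (P), unless (i) holds,
and Theorem~\ref{t:main} does not contain Theorem~\ref{t:NZ} for general
nonconformal flows. Also, our $\gamma$ is not explicit.

The harmonic analysis behind (i) and (ii) is the following uncertainty
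principle, in which $B_s$ is the ball of radius $s$ centered at the origin.

\begin{thm}\label{t:fup}
For $d\ge1$, $\nu\in(0,1)$ and $\varrho\in(1/2,1]$ there are $\beta,C>0$ with
the following property. Let $0<h<1$ and let $\cX,\cY\subset B_1\subset\RR^d$ be
compact. Suppose that there are no subspace $V\subset\RR^d$, points $x,\xi$ and
scales $s,s'\in[h^\varrho,h^{1-\varrho}]$ for which both
\begin{equation}\label{eq:flat}
x+(V\cap B_s)\subset\cX+B_{\nu s},\qquad
\xi+(V^\perp\cap B_{s'})\subset\cY+B_{\nu s'} .
\end{equation}
Then
\[
\|\one_{\cX+B_{h^\varrho}}(x)\,\one_{\cY+B_{h^\varrho}}(hD)\|_{L^2\to L^2}\le Ch^\beta .
\]
\end{thm}

For $\varrho=1$ the estimate fails when $\cX$ and $\cY$ contain discs in $V$ and
$V^\perp$. The theorem says that approximate configurations of this kind are
the only obstruction. It contains the estimates of \cite{BD} for $d=1$ and of
\cite{Co1}, where one set is porous on balls and the other on lines. Analogues
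for discrete Cantor sets were proved by arithmetic methods in
\cite{Co2,JZZ2,LZ}. A continuous version with symmetric hypotheses is stated as
an open problem in \cite{LZ}.

Finally, the resolvent estimate of \cite{NZ} extends to our setting.

\begin{thm}\label{t:res}
Let $P(h)$ be given by \eqref{eq:P} and assume one of {\rm(i)--(iii)}. Then for
$\chi\in C_c^\infty(\RR^n)$, $E\in I$ and small $h$,
\[
\|\chi(P(h)-E-i0)^{-1}\chi\|_{L^2\to L^2}\le C\,\frac{\log(1/h)}h .
\]
\end{thm}

\medskip\noindent{\bf Notation.}
Positive constants $C,c$ are independent of $h$ and may differ between
occurrences. Norms of functions and $\cO(h^\infty)$ remainders are in $L^2$.
Closed sets {\em converge} if their distance functions converge locally
uniformly. Any sequence of closed sets meeting a fixed ball has a convergent
subsequence. We suppress sequence indices and pass to subsequences freely.

\section{Outline of the proof}\label{s:outline}

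A resonant state with $\Im z=o(h)$ loses only a factor $h^{o(1)}$ during a time
of order $\log(1/h)$. We will show that it must lose a fixed power of $h$.

Let $\alpha$ be the H\"older exponent of the invariant laminations. We cover
$K_E$ by balls of radius $R=h^{1/(2+\alpha)}$. In each ball there are linear
symplectic coordinates in which, up to an error $R^{1+\alpha}\ll h^{1/2}$, the
incoming tail is $\{x\in\cX\}$ and the outgoing tail is $\{\xi\in\cY\}$
(\S\ref{s:cl}). The resonant state has its frequencies near $\cY$, and only the
part located near $\cX$ survives (\S\ref{s:qd}). It remains to prove an
uncertainty estimate for $\cX$ and $\cY$. Reductions of this type were
introduced in \cite{DZa,BD}, and in variable curvature in \cite{DJN,Va}. Ours
uses only the propagation of wave packets for a bounded time.

If the uncertainty estimate fails, a blow-up produces a tempered distribution
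$g\ne0$, with $g$ and $\hat g$ supported {\em exactly} in magnified limits of
$\cX$ and $\cY$. Every line normal to $\supp g$ then lies in every blow-down of
$\supp\hat g$ (\S\ref{s:up}). This forces flat pieces in the limits of $\cX$ and
$\cY$. The flow magnifies these pieces into discs contained in the trapped set,
which contradicts the assumption on its dimension.

Under (C$_k$) we blow up along balls, and the flow magnifies the directions in
$F$. Working in the fastest directions is an idea of \cite{DJe,ADM}. Under (P)
we blow up along ellipsoids adapted to the flow. The condition $\kappa<2$ makes
them fit between the scales $R^{1+\alpha}$ and $R$.

The statement about normals is proved like the theorems of Holmgren and
Kashiwara in \cite{Sj} and \cite[\S\S8.5, 9.6]{Ho}. The point here is that a
subsequence of scales is enough. For $d=1$ it is a form of Beurling's gap
theorem \cite[Chapter VII]{Ko}. It takes the place of the Beurling--Malliavin
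theorem used in \cite{BD,Co1}. Compactness was used for related uniqueness
estimates in \cite{JM}.

\section{Preliminaries and Assumptions}\label{s:pr}

\subsection{Assumptions on $P(h)$}\label{s:ass}
We use the semiclassical calculus of \cite{Zw12}, on half-densities. We write
$a^w$ for the Weyl quantization, defined with a fixed atlas.

The operator $P=P(h)$ belongs to the class of \cite[\S3.2]{NZ}. Thus $X$ is an
$n$-manifold with finitely many Euclidean ends, and $P$ is a self-adjoint
semiclassical pseudodifferential operator of order two, elliptic for large
$\xi$. Near infinity it is a differential operator whose coefficients are
holomorphic in a complex conic neighbourhood and tend to those of
$-h^2\Delta$. These assumptions make $K_I$ compact. Otherwise they enter only
through the following fact.

\begin{lem}[{\cite[\S8]{NZ}}]\label{l:states}
Let $h\to0$ along a sequence and let $z\in\Res(P(h))$ satisfy $\Re z\to E$,
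$\Im z\ge-Ch$. There are solutions of $(P-z)u=0$, bounded in $L^2_\loc$, with
$\WFh(u)\subset\Gamma_E^+$, and such that $\|b^wu\|\ge c_b>0$ for small $h$
whenever $b\in C_c^\infty(T^*X)$ does not vanish on $K_E$.
\end{lem}

In \cite{NZ} the states are normalized near the projection of $K_E$. The lower
bound follows by propagation of singularities, since backward orbits in
$\Gamma_E^+$ tend to $K_E$.

\subsection{Hyperbolicity}\label{s:hyp}
We recall some standard facts \cite{FH}, all uniform in $E\in I$. Put $d=n-1$.
On $K_E$ there is an invariant splitting
\[
T_\rho\,p^{-1}(E)=\RR H_p\oplus E^+_\rho\oplus E^-_\rho,\qquad \dim E^\pm_\rho=d .
\]
In an adapted metric, for some $\Lambda\ge\lambda>0$,
\begin{equation}\label{eq:rates}
e^{\lambda t}|v|\le|d\Phi^{\pm t}v|\le e^{\Lambda t}|v|,\qquad v\in E^\pm_\rho,\ t\ge0 .
\end{equation}
The spaces $E^{\pm0}=E^\pm\oplus\RR H_p$ are Lagrangian. The symplectic form
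$\omega$ makes $E^-$ dual to $E^+$, so that $d\Phi^{-t}|_{E^-}$ is the transpose
of $A^t$.

The local manifolds $W^\pm_\loc(\rho)$ and $W_\loc^{\pm0}(\rho)$ are uniformly
smooth and depend continuously on $\rho$. Near $K_E$, the tail $\Gamma^\pm_E$
is a union of leaves $W_\loc^{\pm0}$. Near $\rho$, the set $K_E$ is homeomorphic
to the product of $K_E\cap W^+_\loc(\rho)$, $K_E\cap W^-_\loc(\rho)$ and an
interval ({\em local product structure}). For $E'$ near $E$, the flows on
$K_{E'}$ and $K_E$ are orbit equivalent by a homeomorphism close to the identity
({\em structural stability}).

The bundles $E^{\pm0}$ are H\"older continuous on $K_E$, with an exponent
$\alpha\in(0,1]$ which we fix. {\em Under {\rm(P)} we can and do take
$\alpha=1$.} This is the bunching criterion of \cite{Ha}, and we recall the
argument. Let $\theta(\rho,\rho')$ be the distance between $E^{+0}_\rho$ and
$E^{+0}_{\rho'}$. For large $T$ and sufficiently close $\rho,\rho'\in K_E$,
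\begin{gather*}
\theta(\Phi^T\rho,\Phi^T\rho')\le C\,m(A^T_\rho)^{-2}\theta(\rho,\rho')+C_T\dist(\rho,\rho'),\\
\dist(\rho,\rho')\le C\|A^T_\rho\|\dist(\Phi^T\rho,\Phi^T\rho'),
\end{gather*}
with $C$ independent of $T$. By (P), for large $T$ the number
$S_\tau=\sup\theta/(\dist+\tau)$ satisfies $S_\tau\le S_\tau/2+C'_T$. Now let
$\tau\to0$. The bundle $E^{-0}$ is treated by reversing time.

\section{The uncertainty principle and its blow-up}\label{s:up}

In this section $d\geq1$ is arbitrary and $\hat g$ is the Fourier transform
without the parameter $h$.

\subsection{Normals to the support}
Let $0\ne g\in\cS'(\RR^d)$ and $S=\supp g$. Suppose that $\supp\hat g$ lies in a
closed set $\cY$, and that $\lambda^{-1}\cY\to\Sigma$ along some sequence
$\lambda\to\infty$.

\begin{lem}\label{l:normal}
If $x\in S$ is a nearest point to $y\in\RR^d$, then $\RR(y-x)\subset\Sigma$.
\end{lem}

\begin{proof}
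Clearly $0\in\Sigma$. We may assume that $x=0$ and $y=r\nu$, with $r>0$ and
$|\nu|=1$. Suppose that $t\nu\notin\Sigma$. Choose $c\in(0,r]$ such that
$\dist(s\nu,\Sigma)\ge2c$ for $|s-t|\le c$. Consider the entire functions
\[
G_\lambda(z)=\Big(\frac\lambda{2\pi}\Big)^{d/2}\int e^{-\lambda(z-x')^2/2}g(x')\,dx'
=\frac1{(2\pi)^d}\int e^{iz\cdot\xi-|\xi|^2/2\lambda}\hat g(\xi)\,d\xi .
\]
In the first integral we may insert a cutoff to the $\lambda^{-1}$-neighbourhood
of $S$, and in the second a cutoff to the $1$-neighbourhood of $\cY$. Since $g$
is tempered, this gives, locally uniformly in $z$ and along our sequence,
\begin{equation}\label{eq:G}
\frac2\lambda\log|G_\lambda(z)|\le|\Im z|^2-
\max\big\{\dist(\Re z,S),\dist(-\Im z,\Sigma)\big\}^2+o(1).
\end{equation}
Let $0<\delta<c/2$ be small and let $a\in\RR^d$, $|a|\le\delta^2$. The function
\[
U(\zeta)=\frac2\lambda\log\big|e^{\lambda\zeta^2/2}G_\lambda(a+\zeta\nu)\big|
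\]
is subharmonic on the rectangle $-\delta\le\Re\zeta\le c-\delta$,
$|\Im\zeta|\le|t|+2c$. We have $\dist(s\nu,S)=s$ for $0\le s\le c$. Hence
\eqref{eq:G} shows that $U\le C\delta^2+o(1)$ on the rectangle. It also shows
that $U\le-3c^2+o(1)$ on the boundary segment $\Re\zeta=c-\delta$,
$|\Im\zeta+t|\le c$.

As $\delta$ varies, the rectangle and the segment are only translated. By Hopf's
lemma the harmonic measure of the segment at $\zeta=0$ is at least $c'\delta$,
with $c'>0$ independent of $\delta$. Therefore
\[
\frac2\lambda\log|G_\lambda(a)|=U(0)\le C\delta^2-3c^2c'\delta+o(1).
\]
For small fixed $\delta$ we conclude that $G_\lambda\to0$ uniformly on
$|a|\le\delta^2$. But $G_\lambda\to g$ as distributions, and $0\in\supp g$. This
is a contradiction.
\end{proof}

\begin{lem}\label{l:flat}
{\rm(a)} If all the lines through $0$ contained in $\Sigma$ are orthogonal to a
vector $v$, then $S+\RR v=S$.

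{\rm(b)} There are a subspace $V$ and points $x\in S$, $\xi\in\Sigma$ such that
\[
\dist(x+v,S)=o(|v|),\quad V\ni v\to0,\qquad
\dist(\xi+\eta,\Sigma)=o(|\eta|),\quad V^\perp\ni\eta\to0 .
\]
\end{lem}

\begin{proof}
Let $\pi(y)\in S$ be a nearest point to $y$. It is a subgradient at $y$ of the
convex function
\[
\varphi(y)=\sup_{x\in S}\big(x\cdot y-|x|^2/2\big)=\big(|y|^2-\dist(y,S)^2\big)/2 .
\]
Thus $\nabla\dist(y,S)^2=2(y-\pi(y))$ almost everywhere. In case (a) this
gradient is orthogonal to $v$ by Lemma~\ref{l:normal}. So $\dist(\cdot,S)$ is
constant along $v$, which proves (a).

For (b) we use Alexandrov's theorem \cite[Chapters 12, 13]{RW}: at almost every
$y$ there is a symmetric matrix $Q$ such that all subgradients at $y+w$ are
$\nabla\varphi(y)+Qw+o(|w|)$. Fix such a $y$ and put $x=\pi(y)$, $\xi=y-x$ and
$V=\operatorname{Ran}Q$. The first estimate holds because
$\pi(y+w)=x+Qw+o(|w|)$ lies in $S$. For $\eta\in V^\perp=\ker Q$,
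Lemma~\ref{l:normal} gives
\[
\Sigma\ni y+\eta-\pi(y+\eta)=\xi+\eta+o(|\eta|),
\]
which is the second estimate.
\end{proof}

\subsection{Blow-up along ellipsoids}
Let $\cX\subset B_1$ be compact. Suppose that we are given matrices $A_j(x)$,
for $x\in\cX$ and $0\le j\le J$, with $\|A_0(x)^{\pm1}\|\le C_0$. Put
\[
Q_j(x,s)=\{y:\ |A_j(x)(y-x)|<s\},\qquad \cX_j=\bigcup_{x\in\cX}Q_j(x,1).
\]
We assume that for all $v\in\RR^d$
\begin{gather}
2|A_j(x)v|\le|A_{j+1}(x)v|\le C_0|A_j(x)v|,\label{eq:E1}\\
Q_j(x,1)\cap Q_j(x',1)\ne\emptyset\ \Longrightarrow\ |A_j(x')v|\le C_0|A_j(x)v| .
\label{eq:E2}
\end{gather}
The simplest example is $A_j=2^j\Id$.

\begin{prop}\label{p:blow}
Consider a sequence of such data, with $C_0$ fixed and $J\to\infty$, and a
sequence of closed sets $\cY$. Suppose that there are functions $f$ with
\[
\|f\|=1,\qquad \supp\hat f\subset\cY,\qquad \|f\|_{L^2(\cX_J)}\ge e^{-o(J)} .
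\]
Then, along a subsequence, there are $j=(1-o(1))J$, $x\in\cX$, $\xi\in\cY$, and
a distribution $g\in\cS'(\RR^d)$ such that
\[
0\in\supp g\subset\lim A_j(x)(\cX-x),\qquad
\supp\hat g\subset\lim A_j(x)^{-T}(\cY-\xi).
\]
\end{prop}

\begin{proof}
{\em Choice of the scale.} Put $\cX_l=\RR^d$ for $l<0$. The sets $\cX_l$
decrease with $l$. Let $\mu_l=\int_{\cX_l}|f|^2$, and choose $\sigma\to0$ so
slowly that $1+\log(1/\mu_J)=o(\sigma J)$. Let $l\le J$ maximize
$e^{\sigma l}\mu_l$, and put $\mu=\mu_l$. Then $l=(1-o(1))J$, and
$\mu_{l-i}\le e^{\sigma i}\mu$ for all $i\ge0$. Choose integers $k\to\infty$
with $\sigma k\to0$, and let $j=l-k$. We obtain $j=(1-o(1))J$ and
\begin{equation}\label{eq:mass}
\mu_{j-i}\le2e^i\mu\quad(i\ge0),\qquad \mu_{j-k}-\mu=o(\mu).
\end{equation}

{\em Localization.} Take a maximal family of disjoint ellipsoids $Q_j(x_a,1)$.
By \eqref{eq:E2}, the sets $Q_j(x_a,1+2C_0)$ cover $\cX_j$. We claim that
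\begin{equation}\label{eq:overlap}
\sum_a\one_{Q_j(x_a,2^i)}\le C_1^{i+1}\one_{\cX_{j-i}},\qquad i\ge0,
\end{equation}
with $C_1$ depending only on $C_0$ and $d$. For $i\le j$ we have
$Q_j(x_a,2^i)\subset Q_{j-i}(x_a,1)$. By \eqref{eq:E2}, those of the latter sets
which contain a given point lie in a bounded dilate of one of them. The
corresponding disjoint sets $Q_j(x_a,1)$ each fill a proportion at least
$cC_0^{-di}$ of this dilate, which gives \eqref{eq:overlap}. For $i>j$ it is
enough to note that there are at most $CC_0^{dj}$ indices $a$.

Let $f_a(y)=|\det A_j(x_a)|^{-1/2}f(x_a+A_j(x_a)^{-1}y)$. Define $f'_a$ in the
same way from $f\one_{\RR^d\setminus\cX_l}$. Fix $\phi\in C_c^\infty$ equal to
$1$ on $B_{1+2C_0}$. Summing over dyadic shells and using \eqref{eq:mass} and
\eqref{eq:overlap}, we find that for a large fixed $N$ and some $\theta\to0+$
\begin{equation}\label{eq:three}
\sum_a\|\phi f_a\|^2\ge\mu,\qquad
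\sum_a\|\la y\ra^{-N}f_a\|^2\le C\mu,\qquad
\sum_a\|\la y\ra^{-N}f'_a\|^2\le\theta\mu .
\end{equation}
In the last sum, the shells with $i\le k$ are controlled by the second estimate
in \eqref{eq:mass}, and the others by the first.

{\em Choice of the point and the frequency.} Put
$\|u\|_*=\|\la D\ra^{-N}\la y\ra^{-N}u\|$ and $e_\eta(y)=e^{-iy\cdot\eta}$. By
Plancherel's theorem,
\[
\int\|e_\eta u\|_*^2\,d\eta=c_N\|\la y\ra^{-N}u\|^2,\qquad
\int|\la e_\eta u,\phi\ra|^2\,d\eta=(2\pi)^d\|\bar\phi u\|^2 .
\]
So by \eqref{eq:three} there are $a$ and $\eta$ for which
\[
\|e_\eta f_a\|_*^2+\theta^{-1}\|e_\eta f'_a\|_*^2\le C|\la e_\eta f_a,\phi\ra|^2\ne0 .
\]
The functions $e_\eta f_a/\la e_\eta f_a,\phi\ra$ are bounded in the Hilbert norm
$\|\cdot\|_*$. Let $g\in\cS'$ be a weak limit. Then $\la g,\phi\ra=1$, so
$g\neq0$. The inclusion for $\supp\hat g$ holds with $x=x_a$ and
$\xi=A_j(x_a)^T\eta$.

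The contribution of $f_a'$ to the limit is zero, so only the part of $f$ on
$\cX_l$ matters. Suppose that $Q_l(x',1)$ meets $Q_j(x_a,s)$, with $s$ fixed. By
\eqref{eq:E1} and \eqref{eq:E2}, the matrix $A_j(x')A_j(x_a)^{-1}$ and its
inverse are bounded in terms of $s$. The rescaled image of $Q_l(x',1)$ thus has
diameter $\cO_s(2^{-k})\to0$. This gives the inclusion for $\supp g$.

Finally, choose a point of $\supp g$ and a point of $\supp\hat g$. They are
limits of rescaled points $x'\in\cX$ and $\xi'\in\cY$. We replace $x,\xi$ by
$x',\xi'$. By the comparison of matrices just used, this changes $g$ by a
translation, a modulation and an invertible linear map, and gives
$0\in\supp g$.
\end{proof}

\subsection{Proof of Theorem \ref{t:fup}}
If the theorem fails, there is a sequence $h\to0$, with sets satisfying the
hypothesis, for which the norm is at least $h^{o(1)}$. We apply
Proposition~\ref{p:blow} with $A_j=2^j\Id$, $2^J\le h^{-1/2}<2^{J+1}$, and with
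the closure of $h^{-1}(\cY+B_{h^\varrho})$ as the frequency set. Both $2^{-j}$
and $2^jh$ are $h^{1/2+o(1)}$. In particular $h^\varrho=o(2^jh)$, so for some
$x\in\cX$ and $\xi\in\cY$
\[
\supp g\subset\lim2^j(\cX-x),\qquad
\supp\hat g\subset\cY_\infty=\lim(2^jh)^{-1}(\cY-\xi).
\]
Let $\Sigma$ be a limit of $\lambda^{-1}\cY_\infty$, and take $V$ from
Lemma~\ref{l:flat}(b). For a small $\sigma>0$, a translate of $V\cap B_\sigma$
lies within $\nu\sigma/4$ of $\supp g$, and a translate of
$V^\perp\cap B_\sigma$ lies within $\nu\sigma/4$ of $\Sigma$. Fix a large
$\lambda$ in the sequence defining $\Sigma$. For small $h$ we obtain
\eqref{eq:flat} with $s=\sigma2^{-j}$ and $s'=\sigma\lambda2^jh$. These scales
lie in $[h^\varrho,h^{1-\varrho}]$, which contradicts the hypothesis.\qed

\section{Classical Dynamics}\label{s:cl}

\subsection{The tails near the trapped set}
For $E\in I$ we write
\[
d^\pm(q)=\dist(q,\Gamma_E^\pm),\qquad e(q)=|p(q)-E| .
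\]
On compact sets $e\le Cd^\pm$.

\begin{lem}\label{l:dist}
There are $t_0,c,C>0$ such that, if $\dist(q,K_E)<c$, then
\begin{gather*}
\dist(q,K_E)\le C\big(d^+(q)+d^-(q)\big),\\
d^\pm(\Phi^{\pm t_0}q)\le\tfrac14d^\pm(q)+Ce(q),\qquad
d^\mp(\Phi^{\pm t_0}q)\ge4d^\mp(q)-Ce(q).
\end{gather*}
\end{lem}

\begin{proof}
Moving $q$ by $\cO(e(q))$, we may assume that $p(q)=E$. The nearest points of
$\Gamma_E^\pm$ lie on uniformly transversal local leaves. These leaves meet in
$K_E$, which gives the first inequality.

Next take a chart of the energy surface and $\rho\in K_E$ near $q$. The nearest
leaf of $\Gamma_E^+$ contains a point $q'$ with $q-q'\in E^-_\rho$ and
$|q-q'|\le Cd^+(q)$. If $t_0$ is large, and then $c$ is small, \eqref{eq:rates}
gives $\dist(\Phi^{t_0}q,\Phi^{t_0}q')\le d^+(q)/4$. The other sign is symmetric.
The third inequality is the second one, with the opposite sign, applied to
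$\Phi^{\pm t_0}q$.
\end{proof}

For $\rho\in K_E$ we choose, in a chart of $T^*X$, affine symplectic coordinates
\begin{equation}\label{eq:coord}
(x_0,x,\xi_0,\xi)\in\RR\times\RR^d\times\RR\times\RR^d
\end{equation}
centered at $\rho$. We require that $H_p(\rho)=\partial_{x_0}$, that $E_\rho^+$
be the $x$-plane and that $E^-_\rho$ be the $\xi$-plane. Then $dp(\rho)=d\xi_0$.
The changes of variables and their inverses can be taken uniformly bounded. We
put
\[
\cX_\rho=x\big(K_E\cap W^+_\loc(\rho)\big),\qquad
\cY_\rho=\xi\big(K_E\cap W^-_\loc(\rho)\big),
\]
where the local manifolds are closed discs.

\begin{lem}\label{l:prod}
Let $R$ be small and $|q-\rho|=\cO(R)$. Then $e(q)=|\xi_0(q)|+\cO(R^2)$, and
\begin{align*}
\dist(x(q),\cX_\rho)&\le Cd^-(q)+\cO(R^{1+\alpha}),\\
|\xi_0(q)|+\dist(\xi(q),\cY_\rho)&\le Cd^+(q)+\cO(R^{1+\alpha}).
\end{align*}
If $v\in E_\rho^{\pm0}$ and $|v|=\cO(R)$, then $d^\pm(q+v)-d^\pm(q)$ and
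$e(q+v)-e(q)$ are $\cO(R^{1+\alpha})$. If $x\in\cX_\rho$ and $\xi\in\cY_\rho$ are
$\cO(R)$, then $(0,x,0,\xi)$ lies within $\cO(R^{1+\alpha})$ of $K_E$.
\end{lem}

\begin{proof}
The statements about $e$ follow from Taylor's formula. A leaf of $\Gamma_E^\pm$
passing within $\cO(R)$ of $\rho$ meets $W^\mp_\loc(\rho)$ at a point of $K_E$
within $\cO(R)$ of $\rho$. Its tangent planes near that point are therefore
$\cO(R^\alpha)$-close to $E^{\pm0}_\rho$. So in a ball of radius $\cO(R)$ the leaf
is $\cO(R^{1+\alpha})$-close to a translate of $E_\rho^{\pm0}$. This gives the
statements about $d^\pm$. For the last one, intersect the weak stable leaf
determined by $x$ with the weak unstable leaf determined by $\xi$ and with
$\{x_0=0\}$.
\end{proof}

\subsection{Magnification by the flow}
Let $\gamma_\rho$ be the parametrization of $W^+_\loc(\rho)$ by the coordinate
$x$. For $y\in\cX_\rho$ near $0$ and $t\ge0$, put
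$A^t(y)=d(\Phi^t\circ\gamma_\rho)(y)$. We identify its range isometrically with
$\RR^d$, and define
\[
G_t(v)=\Phi^t\gamma_\rho(y+L_tv),\qquad
L_t=\begin{cases}\|A^t(y)\|^{-1}\Id&\text{when using (C$_k$),}\\
A^t(y)^{-1}&\text{when using (P).}\end{cases}
\]

\begin{lem}\label{l:mag}
For some $c>0$ the maps $G_t:B_c\to W^+_\loc(\Phi^t\gamma_\rho(y))$ are bounded in
$C^2$, uniformly in $\rho$, $y$ and $t$. The same holds for the stable manifolds
and the reversed flow.
\end{lem}

\begin{proof}
We use charts on the unstable manifolds which are tangent to the identity of
$E^+$. Let $\Psi$ be the expression of $\Phi^T$ in these charts. Then
$G_{t+T}=\Psi\circ G_t\circ D$, where $D=L_t^{-1}L_{t+T}$ has norm at most $1$.
For a large fixed $T$,
\begin{equation}\label{eq:D}
\|d\Psi(0)\|\,\|D\|^2\le1/4 .
\end{equation}
Under (P) this holds because $D=d\Psi(0)^{-1}$. Under (C$_k$), restricting to $F$
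gives $\|A^{t+T}(y)\|\ge c\|d\Psi(0)\|\,\|A^t(y)\|$. Hence
$\|D\|\le C/\|d\Psi(0)\|$, and \eqref{eq:D} follows.

We have $\|dG_t(0)\|=1$. Suppose that $\|d^2G_t\|\le C_1$ on $B_c$, where
$cC_1\le1$. Then $\|dG_t\|\le2$. If $c$ is small, $\|d\Psi\|\le2\|d\Psi(0)\|$ on
$G_t(B_c)$. The chain rule and \eqref{eq:D} give
\[
\|d^2G_{t+T}\|\le C_1/2+4\|d^2\Psi\|_\infty\quad\text{on }B_c .
\]
We choose $C_1\ge8\|d^2\Psi\|_\infty$, large enough also for $0\le t\le T$, and
then choose $c$. The bound follows by induction. For the stable manifolds,
\eqref{eq:D} follows by transposition.
\end{proof}

Thus every sequence of maps $G_t$ has a $C^1$ limit $G$, with values in the local
unstable manifold of a point of some $K_{E'}$, $E'\in I$. Since $K_I$ is closed,
$G(v)\in K_{E'}$ whenever $v\in B_c$ is a limit of points of
$L_t^{-1}(\cX_\rho-y)$.

\subsection{Lagrangian tangents and dimension}

\begin{lem}\label{l:cube}
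If {\rm(C$_k$)} holds and $K_I$ has a Lagrangian tangent, then some $K_E$,
$E\in I$, contains an embedded cube of dimension $k+1$. Hence {\rm(ii)} implies
{\rm(i)}.
\end{lem}

\begin{proof}
Take a sequence of data as in \eqref{eq:tan} with $\nu\to0$. We may assume that
the energies converge to some $E$, and that $V^\pm$ and $F_\rho$ converge in the
coordinates \eqref{eq:coord}. We denote the limits by $V^\pm$ and $F$, and put
$a=\dim(V^+\cap F)$.

We slide the points of the trapped set given by \eqref{eq:tan} along their weak
stable leaves onto $W^+_\loc(\rho)$. By transversality they move by $o(s_+)$. So
the limit of $s_+^{-1}\cX_\rho$ contains a neighbourhood of $0$ in $V^+$. In the
same way, the limit of $s_-^{-1}\cY_\rho$ contains a neighbourhood of $0$ in
$V^-$.

Apply Lemma~\ref{l:mag} with $y=0$, to the forward and backward flows, choosing
times $t_\pm$ so that $L_{t_\pm}=s_\pm\Id$. We obtain $C^1$ maps $G^\pm$, which
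send neighbourhoods of $0$ in $V^\pm$ to $K_E\cap W^\pm_\loc(\rho^\pm)$. Here
$\rho^\pm=\lim\Phi^{\pm t_\pm}\rho$.

By (C$_k$), $dG^+(0)$ is injective on $F$, so it has rank at least $a$ on $V^+$.
For $v\in F_\rho$, (C$_k$) also gives $|d\Phi^{-t_-}v|\le Cs_-|v|$. Therefore, for
$\eta\in E_\rho^-$,
\[
|\omega(\eta,v)|=|\omega(d\Phi^{-t_-}\eta,d\Phi^{-t_-}v)|\le C|s_-d\Phi^{-t_-}\eta|\,|v| .
\]
It follows that $\ker dG^-(0)$ annihilates $F$. The restriction map $V^-\to F^*$
has rank $k-a$, since its image is the annihilator of $V^+\cap F$. So $dG^-(0)$
has rank at least $k-a$ on $V^-$.

We have found a disc of dimension $a$ in $K_E\cap W_\loc^+(\rho^+)$ and a disc of
dimension $k-a$ in $K_E\cap W^-_\loc(\rho^-)$. The orbit of $\rho$ passes near
$\rho^-$ and later near $\rho^+$. By structural stability, so does an orbit in
$K_E$, at points $\sigma^-$ and $\sigma^+$. The local product structure moves the
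discs to $W^\pm_\loc(\sigma^\pm)$. The backward flow then moves the first disc to
$W^+_\loc(\sigma^-)$. The local product structure at $\sigma^-$ gives the cube.
\end{proof}

\subsection{Pinched flows}\label{s:pinch}
Assume (P). With $b=2^{\Lambda/\lambda}$, define $t_j(y)$ by
$\|A^{t_j(y)}(y)\|=b^j\|A^0(y)\|$, and put
\begin{equation}\label{eq:Aj}
A_j(y)=c_1^{-1}A^{t_j(y)}(y),
\end{equation}
where $c_1>0$ is a small constant. Then
\begin{equation}\label{eq:axes}
\|A_j\|\le Cb^j,\qquad \|A_j^{-1}\|\le Cb^{-j/\kappa}.
\end{equation}

\begin{lem}\label{l:ell}
The matrices \eqref{eq:Aj} satisfy \eqref{eq:E1} and \eqref{eq:E2}, with a
uniform constant $C_0$.
\end{lem}

\begin{proof}
By \eqref{eq:rates}, $t_{j+1}-t_j$ lies between $(\log2)/\lambda$ and
$(\log b)/\lambda$. This gives \eqref{eq:E1}.

Here $dG_t(0)=\Id$, so by Lemma~\ref{l:mag} we can arrange that
$\|dG_t-\Id\|\le1/2$ on $B_{c_1}$. Thus $|d(\Phi^t\gamma_\rho)(y'')v|$ is
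comparable to $|A^t(y)v|$ for $y''\in y+L_tB_{c_1}$. These ellipsoids decrease
with $t$. Suppose that $y''\in Q_j(y,1)\cap Q_j(y',1)$, with
$t=t_j(y)\le t_j(y')$. Comparing through $y''$, we see that $|A^t(y)v|$ and
$|A^t(y')v|$ are comparable. In particular $\|A^t(y')\|\ge cb^j$, so
$t_j(y')-t$ is bounded. This proves \eqref{eq:E2}.
\end{proof}

\begin{lem}\label{l:lines}
Assume {\rm(iii)}. Consider a sequence of $\rho\in K_I$, points $y\in\cX_\rho$
with $y\to0$, and matrices $B$ with $\|B^{-1}\|\to0$, such that
$B(\cX_\rho-y)\to Z$. Then the lines through $0$ contained in $Z$ lie in a proper
subspace. The same holds with $\cY_\rho$ in place of $\cX_\rho$. If $B=A_j(y)$,
then $Z$ contains no line through $0$.
\end{lem}

\begin{proof}
Choose $t$ so that $\|A^t(y)B^{-1}\|=1$, and let $\Pi\ne0$ be a limit of
$A^t(y)B^{-1}$. For small $v$,
\[
\Phi^t\gamma_\rho(y+B^{-1}v)=G_t(A^t(y)B^{-1}v)\longrightarrow G(\Pi v),\qquad dG(0)=\Id .
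\]
A line through $0$ in $Z$ which is not in $\ker\Pi$ would thus give an arc in the
intersection of some $K_{E'}$ with a local unstable manifold. Flowing this arc
produces a square in $K_{E'}$, contrary to $\dim K_{E'}\le1$. If $B=A_j(y)$, then
$t-t_j(y)$ is bounded, so $\Pi$ is invertible.
\end{proof}

\section{Quantum Dynamics}\label{s:qd}

The goal of this section is the following local statement.

\begin{prop}\label{p:local}
Assume one of {\rm(i)--(iii)}. Let $h\to0$ along a sequence, and let $z=E+o(h)$,
where $E=E(h)\in I$ tends to $E_\infty$. Suppose that $u$ is bounded in
$L^2_\loc$ and that, microlocally in a neighbourhood of $K_{E_\infty}$,
\[
(P-z)u=\cO(h^\infty),\qquad \WFh(u)\subset\Gamma^+_{E_\infty}.
\]
Then $\|\chi^wu\|\to0$ for some $\chi\in C_c^\infty(T^*X)$ equal to $1$ near
$K_{E_\infty}$.
\end{prop}

We use three scales:
\[
R=h^{1/(2+\alpha)},\qquad r=h^\delta R,\qquad \eps=h^{-3\delta}R^{1+\alpha}.
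\]
They satisfy $r^3\le h$, $h/r=h^{2\delta}\eps$ and $h/r^2=h^{-2\delta}R^\alpha$.
We fix $\delta>0$ so small that
\begin{equation}\label{eq:delta}
r^2\ge h,\qquad \eps\le r,\qquad \eps^2\le h^{1+3\delta},
\end{equation}
and, in case (iii), so that
\begin{equation}\label{eq:delta2}
\eps^{1+1/\kappa}\le h^{1+\delta}.
\end{equation}
The last condition can be met because in that case $\alpha=1$,
$\eps=h^{2/3-3\delta}$ and $\kappa<2$.

\subsection{Wave packets}
We work in a chart of $X$. Let $q$ range over a compact subset of $T^*\RR^n$, and
let $L$ be a Lagrangian plane. An affine function $\ell$ is {\em admissible} if
\[
\ell(q)=0,\qquad |d\ell|\le r/h,\qquad \big|d\ell|_L\big|\le1/r .
\]
An $h$-dependent function $v$ is a {\em packet at $(q,L)$} if
$\|\ell_1^w\cdots\ell_k^wv\|\le C_k$ for all $k\ge0$ and all admissible $\ell_i$.
This is a version of the usual notion of iterated regularity. All statements
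about packets are uniform for given constants $C_k$. The class does not change
when $L$ is moved by $\cO(h/r^2)$.

Move $(q,L)$ to $(0,\{\xi=0\})$ by a metaplectic operator quantizing an affine
symplectic isometry, and make the unitary dilation $x=ry$. The admissible
operators become bounded linear combinations of $y_i$ and $D_{y_i}$. So packets
become the bounded families in $\cS(\RR^n)$. We call this the {\em normal form}.

Let $\varphi_{q,L}$ be the packet whose normal form is the normalized Gaussian.
For every $f\in L^2$,
\begin{equation}\label{eq:resol}
f=(2\pi h)^{-n}\int\la f,\varphi_{q',L}\ra\,\varphi_{q',L}\,dq' .
\end{equation}
For a packet $v$ at $(q,L)$, the coefficients are Schwartz functions of the
rescaled variable. Truncating them at $h^{-\delta}$ gives
\begin{equation}\label{eq:expand}
v=\int\varphi_{q',L}\,d\mu(q')+\cO(h^\infty),\qquad
\supp\mu\subset q+(L\cap B_R)+B_{h^\delta\eps},
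\end{equation}
where $\mu$ is a complex measure of bounded total variation.

\begin{lem}\label{l:pack}
Let $v$ be a packet at $(q,L)$.

{\rm(a)} If $\partial^\beta\psi=\cO(R^{-|\beta|})$ for all $\beta$, then $\psi^wv$
is a packet at $(q,L)$. It is $\cO(h^\infty)$ if $\dist(q,\supp\psi)\ge R$.

{\rm(b)} If $a$ is bounded in $C_c^\infty$ and $a(q)=0$, then $r^{-1}a^wv$ is a
packet at $(q,L)$. If also $da(q)|_L=\cO(h/r^2)$, so is $(r/h)a^wv$.

{\rm(c)} If $T$ is a compactly microlocalized Fourier integral operator of order
$0$, associated with a symplectomorphism $\Theta$, then $Tv$ is a packet at
$(\Theta(q),d\Theta\,L)$.
\end{lem}

\begin{proof}
In the normal form, $\psi$ becomes a symbol with all derivatives bounded. In the
second case of (a) it vanishes on the ball of radius $h^{-\delta}$. This proves
(a).

Each symbol in (b) becomes a symbol vanishing at $0$, with bounded gradient at
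$0$ and bounded derivatives of order at least two. For $(r/h)a$ this uses
$r^3\le h$. Such symbols act boundedly on $\cS$, which proves (b).

For (c), let $\ell$ be admissible at $(\Theta(q),d\Theta\,L)$. Egorov's theorem
gives
\[
\ell^wT=T\,(r/h)a^w+T',
\]
where $a$ is a cutoff of $(h/r)\,\ell\circ\Theta$, and $T'$ lies in a bounded
family of operators of the same type as $T$. By (b), $\ell^wTv=Tv'+T'v$ with $v'$
a packet at $(q,L)$. The required bounds follow by induction on the number of
factors.
\end{proof}

Part (c) applies to changes of chart. So packets are defined on $X$, modulo
$\cO(h^\infty)$.

\subsection{The open propagator}
Let $u$ be as in Proposition~\ref{p:local}. Fix a small neighbourhood $\cU$ of
$K_{E_\infty}$. For small $h$, Lemma~\ref{l:dist} applies in $\cU$ at the energy
$E=E(h)$. Choose $\chi\in C_c^\infty(T^*X;[0,1])$, equal to $1$ near
$K_{E_\infty}$, such that
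\[
\supp\chi\cup\Phi^{-t_0}(\supp\chi)\subset\cU,\qquad
\chi=1\ \text{ near }\Phi^{-t_0}\big(\supp\chi\cap\Gamma^+_{E_\infty}\big).
\]
This is possible because, on $\Gamma^+_{E_\infty}$, the map $\Phi^{-t_0}$ divides
the distance to $\Gamma^-_{E_\infty}$ by at least four. Put
\[
M=\chi^we^{-it_0P/h},\qquad w=\chi^wu,\qquad N=\lceil\log_2(1/h)\rceil .
\]
The sharp G{\aa}rding inequality gives $\|M\|\le1+Ch$. Duhamel's formula,
Egorov's theorem and the condition on $\WFh(u)$ give
$Mw=e^{-it_0z/h}w+\cO(h^\infty)$. Hence
\begin{equation}\label{eq:eig}
M^Nw=e^{-iNt_0z/h}w+\cO(h^\infty),\qquad |e^{-iNt_0z/h}|=h^{o(1)} .
\end{equation}
Commuting $P$ repeatedly with $\chi^w$ also gives
\begin{equation}\label{eq:energy}
\|(P-E)^kw\|\le C_kh^k .
\end{equation}

From now on $d^\pm$ and $e$ refer to the energy $E=E(h)$. A packet at $(q,L)$ is
{\em aligned with $E^{\pm0}$} if, for some $\rho\in K_E$, we have
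$|q-\rho|=\cO(R)$ and $L$ is within $\cO(R^\alpha)$ of $E^{\pm0}_\rho$.

\begin{lem}\label{l:escape}
There are $\eta,C_1>0$ such that the following holds for packets $v$ at $(q,L)$.

{\rm(a)} Suppose that $e(q)\le\eta d^-(q)$. If $d^-(q)\ge C_1R$, or if
$d^-(q)\ge\eps$ and $v$ is aligned with $E^{-0}$, then $M^Nv=\cO(h^\infty)$.

{\rm(b)} If $d^+(q)\ge C_1R$, or if $d^+(q)\ge\eps$ and $v$ is aligned with
$E^{+0}$, then $\la w,v\ra=\cO(h^\infty)$.
\end{lem}

\begin{proof}
(a) If $q\notin\cU$, then $Mv=\cO(h^\infty)$. Otherwise $Mv$ is a packet at
$(\Phi^{t_0}q,d\Phi^{t_0}L)$, and we expand it by \eqref{eq:expand}. The
Gaussians which appear form a bounded family of packets, with constants
independent of $v$. So we can repeat this step $N$ times. The total variation of
the measures grows at most like $C^N=h^{-\cO(1)}$, and the remainders stay
$\cO(h^\infty)$. It is enough to show that every sequence of successive centers
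leaves $\cU$ in fewer than $N$ steps.

Let $q'$ be a center following $q$. By Lemma~\ref{l:dist},
\begin{equation}\label{eq:step}
d^-(q')\ge4d^-(q)-Ce(q)-\tau,\qquad e(q')\le e(q)+\tau,
\end{equation}
with $\tau=CR$. Choose $\eta\le1$ with $C\eta\le1$. If $e(q)\le\eta d^-(q)$ and
$\tau\le\eta d^-(q)$, then
\begin{equation}\label{eq:double}
d^-(q')\ge2d^-(q),\qquad e(q')\le\eta d^-(q').
\end{equation}
For large $C_1$ this applies at every step once $d^-\ge C_1R$.

Now suppose that $v$ is aligned and $\eps\le d^-(q)<C_1R$. Let $\rho'\in K_E$ be
a nearest point to $\Phi^{t_0}q$. By invariance and H\"older continuity,
$d\Phi^{t_0}L$ is within $\cO(R^\alpha)\ll h/r^2$ of $E^{-0}_{\rho'}$. So we may
use the plane $E^{-0}_{\rho'}$ in \eqref{eq:expand}. By Lemma~\ref{l:prod},
\eqref{eq:step} then holds with $\tau=\cO(h^\delta\eps)$, and we again obtain
\eqref{eq:double}. Moreover
\[
d^+(q')\le\tfrac14d^+(q)+CR .
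\]
As long as $d^-<C_1R$, the centers therefore stay within $C'R$ of $K_E$, with $C'$
independent of the number of steps. The new packets are thus aligned, with
uniform constants.

In all cases $d^-$ at least doubles at each step. Since $2^N\eps\to\infty$, this
proves (a).

(b) If $e(q)\le\eta d^+(q)$, the same argument with time reversed gives
$(M^*)^Nv=\cO(h^\infty)$, and we use \eqref{eq:eig}. Suppose that
$e(q)>\eta d^+(q)$. Lemma~\ref{l:pack}(b) gives
$\|(P-p(q))^kv\|\le C_k\tau^k$ with $\tau=r$. For an aligned packet we can take
$\tau=h/r$, since $dp(q)|_L=\cO(R^\alpha)$. Writing
$p(q)-E=(P-E)-(P-p(q))$ and using \eqref{eq:energy}, we get
\[
e(q)^k|\la w,v\ra|\le C_k\tau^k .
\]
In both cases $\tau/e(q)\le Ch^\delta$, and $k$ is arbitrary.
\end{proof}

The remaining ingredient is the uncertainty estimate in a single ball. For $C>0$
put
\[
\cX_\rho^C=(\cX_\rho\cap\overline B_{CR})+\overline B_{C\eps},\qquad
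\cY_\rho^C=(\cY_\rho\cap\overline B_{CR})+\overline B_{C\eps}.
\]

\begin{prop}\label{p:cell}
Assume one of {\rm(i)--(iii)}. For every $C$ there is $\beta>0$ such that, for
small $h$ and all $\rho\in K_I$,
\[
\|\one_{\cX_\rho^C}(x)\,\one_{\cY_\rho^C}(hD_x)\|_{L^2(\RR^d)\to L^2(\RR^d)}\le h^\beta .
\]
\end{prop}

Its proof is given in \S\ref{s:cell}. We first use it to finish the argument.

\subsection{End of the proof of Theorem \ref{t:main}}
We begin with Proposition~\ref{p:local}. Let $\{\rho_i\}$ be a maximal
$R$-separated subset of $K_E$, and let $C_2$ be a large constant. Choose real
symbols $\psi_i,\tilde\psi_i$ as in Lemma~\ref{l:pack}(a), supported within
$\cO(R)$ of $\rho_i$. We require that $\tilde\psi_i=1$ within distance $R$ of
$\supp\psi_i$, and that $\psi_\infty=1-\sum_i\psi_i$ vanish within distance
$C_2R$ of $K_E$. The supports have bounded overlap, and $R=h^{\delta'}$ with
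$\delta'<1/2$. The calculus of the class $S_{\delta'}$ therefore gives
\begin{equation}\label{eq:orth}
\sum_i\|\psi_i^ww\|^2\le C\|w\|^2,\qquad
\Big\|\sum_i\tilde\psi_i^wg_i\Big\|^2\le C\sum_i\|g_i\|^2 .
\end{equation}
Below, {\em negligible} means $\cO(h^\infty)$. Polynomially large factors, such
as the number of indices $i$ or the constant in \eqref{eq:resol}, do not affect
negligible terms. Contributions of large $|q|$ to \eqref{eq:resol} decay rapidly
because of the compactly supported cutoffs.

{\em Away from the trapped set.} Expand $\psi_\infty^ww$ by \eqref{eq:resol} in
each chart. By Lemmas~\ref{l:pack}(a) and \ref{l:escape}(b), the coefficient at
$q$ is negligible unless $\dist(q,K_E)\ge C_2R/2$ and $d^+(q)\le C_1R$. For such
$q$ we have $e(q)\le CC_1R$, and $d^-(q)\ge(cC_2-C_1)R$ by Lemma~\ref{l:dist}. If
$C_2$ is large, Lemma~\ref{l:escape}(a) applies. Hence
\begin{equation}\label{eq:far}
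M^N\psi_\infty^ww=\cO(h^\infty).
\end{equation}

{\em Frequencies in one ball.} Let $T_i$ be the unitary metaplectic operator
passing to the coordinates \eqref{eq:coord} at $\rho_i$. Put
$f_i=T_i\psi_i^ww\in L^2(\RR^n)$. We expand $f_i$ by \eqref{eq:resol} with
$L=E^{+0}_{\rho_i}=\{\xi_0=0,\ \xi=0\}$. By Lemmas~\ref{l:pack}(a) and
\ref{l:escape}(b), the coefficient at $q$ is negligible unless $|q|=\cO(R)$ and
$d^+(q)\le\eps$. These Gaussians have width $h/r=h^{2\delta}\eps$ in
$(\xi_0,\xi)$. So Lemma~\ref{l:prod} gives, for some $C_3$,
\begin{equation}\label{eq:freq}
f_i=\one_{[-C_3\eps,C_3\eps]}(hD_{x_0})\,\one_{\cY^{C_3}_{\rho_i}}(hD_x)f_i+\cO(h^\infty).
\end{equation}

{\em Positions in one ball.} Take $C_4\gg C_3$ and split
\[
f_i=f_i'+f_i'',\qquad f_i'=\one_{\cX^{C_4}_{\rho_i}}(x)f_i .
\]
We expand $f_i''$ by \eqref{eq:resol} with $L=E^{-0}_{\rho_i}=\{\xi_0=0,\ x=0\}$.
These Gaussians have width $h^{2\delta}\eps$ in $(\xi_0,x)$. Multiplication by a
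function of $x$ commutes with $D_{x_0}$. So the coefficient at $q$ is negligible
unless
\[
|\xi_0(q)|\le2C_3\eps,\qquad
\dist\big(x(q),\cX_{\rho_i}\cap\overline B_{C_4R}\big)\ge C_4\eps/2 .
\]
After we apply $\tilde\psi_i^wT_i^*$, only the terms with $|q|\le CR$ remain,
where $C$ does not depend on $C_4$. They are packets aligned with $E^{-0}$. By
Lemma~\ref{l:prod} they satisfy $e(q)\le3C_3\eps$ and $d^-(q)\ge cC_4\eps$. If
$C_4$ is large, Lemma~\ref{l:escape}(a) gives
\begin{equation}\label{eq:pos}
M^N\tilde\psi_i^wT_i^*f_i''=\cO(h^\infty).
\end{equation}

{\em Conclusion.} We have $\psi_i^ww=\tilde\psi_i^wT_i^*f_i+\cO(h^\infty)$. So
\eqref{eq:far} and \eqref{eq:pos} show that
\[
M^Nw=M^N\sum_i\tilde\psi_i^wT_i^*f_i'+\cO(h^\infty).
\]
By \eqref{eq:freq} and Proposition~\ref{p:cell},
$\|f_i'\|\le h^\beta\|f_i\|+\cO(h^\infty)$. Since $\|M^N\|\le2$, \eqref{eq:orth}
gives $\|M^Nw\|\le Ch^\beta$. Then \eqref{eq:eig} gives
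$\|w\|\le h^{\beta-o(1)}$. This proves Proposition~\ref{p:local}.

If \eqref{eq:gap} fails for all $\gamma$ and $h_0$, there is a sequence $h\to0$ of
resonances $z=E(h)+o(h)$, with $E(h)\in I$ convergent. The states given by
Lemma~\ref{l:states} then contradict Proposition~\ref{p:local}. This proves
Theorem~\ref{t:main}, and with it Theorem~\ref{t:conf}.\qed

\section{Proof of the uncertainty estimate}\label{s:cell}

We now prove Proposition~\ref{p:cell}. By Lemma~\ref{l:cube} it is enough to
treat cases (i) and (iii).

\subsection{Trapped sets without Lagrangian tangents}
Define $\varrho$ by $h^\varrho=h^{-\delta}\eps$. By \eqref{eq:delta},
$\varrho>1/2$. We check that, for a small $\nu$ and small $h$,
Theorem~\ref{t:fup} applies to
\[
\cX=\cX_\rho\cap\overline B_{CR},\qquad \cY=\cY_\rho\cap\overline B_{CR} .
\]
This gives the estimate, after a decrease of $\beta$.

Suppose that \eqref{eq:flat} holds. Choose $x_1\in\cX$ and $\xi_1\in\cY$ with
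$|x_1-x|\le\nu s$ and $|\xi_1-\xi|\le\nu s'$. By Lemma~\ref{l:prod} there is
$\rho'\in K_E$ within $\cO(R^{1+\alpha})$ of $(0,x_1,0,\xi_1)$. Note that
$R^{1+\alpha}=o(\min(s,s'))$.

For $v\in V\cap B_s$, the point $x_1+v$ is within $2\nu s$ of $\cX$. By
Lemma~\ref{l:prod} again, $\rho'+(0,v,0,0)$ is within $(2\nu+o(1))s$ of $K_E$.
Likewise $\rho'+(0,0,0,\eta)$ is within $(2\nu+o(1))s'$ of $K_E$, for
$\eta\in V^\perp\cap B_{s'}$. The spaces $E^\pm_{\rho'}$ are $o(1)$-close to the
$x$- and $\xi$-planes. So there is $V^+\subset E^+_{\rho'}$ which is $o(1)$-close
to $V$, and its annihilator $V^-$ is $o(1)$-close to $V^\perp$.

We obtain \eqref{eq:tan} at $\rho'$, with a bounded multiple of $\nu$ in place of
$\nu$, and with scales $cs,cs'\to0$. For small $\nu$ this is excluded by (i).

\subsection{Pinched flows}
Assume (iii), and suppose that the estimate fails. Then there is a sequence of
$h\to0$ and $\rho\in K_I$ for which the norm is at least $h^{o(1)}$. We apply
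Proposition~\ref{p:blow} to the set $\cX_\rho\cap\overline B_{CR}$, the matrices
\eqref{eq:Aj}, and the frequency set $h^{-1}\cY^C_\rho$. This is allowed by
Lemma~\ref{l:ell}. We take $J$ maximal with $b^J\eps\le c$, where $c$ is so small
that $\cX_\rho^C\subset\cX_J$.

We obtain $g$, $x$ and $j$, with $b^j=\eps^{-1+o(1)}$. By \eqref{eq:axes} and
\eqref{eq:delta2},
\[
h^{-1}\eps\,\|A_j(x)^{-1}\|\le h^{-1}\eps^{1+1/\kappa+o(1)}\longrightarrow0 .
\]
So the thickening of $\cY_\rho$ disappears in the limit. For some
$\xi\in\cY_\rho$, $\xi\to0$, we have
\begin{gather*}
0\in\supp g\subset\cX_\infty=\lim A_j(x)(\cX_\rho-x),\\
\supp\hat g\subset\cY_\infty=\lim h^{-1}A_j(x)^{-T}(\cY_\rho-\xi).
\end{gather*}
Let $\Sigma$ be a limit of $\lambda^{-1}\cY_\infty$, $\lambda\to\infty$. By a
diagonal argument, in which $\lambda$ grows slowly as $h\to0$,
\[
\Sigma=\lim B(\cY_\rho-\xi),\qquad B=(\lambda h)^{-1}A_j(x)^{-T},\qquad
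\|B^{-1}\|\le C\lambda h/\eps\longrightarrow0 .
\]
By Lemma~\ref{l:lines}, all the lines through $0$ in $\Sigma$ are orthogonal to
some $v\ne0$. Lemma~\ref{l:flat}(a) then gives
$\RR v\subset\supp g\subset\cX_\infty$. This contradicts the last assertion of
Lemma~\ref{l:lines}.\qed

\section{Resolvent estimates}\label{s:res}

We prove Theorem~\ref{t:res}. Let $P_\theta$ be the complex scaled operator, with
a small fixed angle and with the scaling performed outside a large ball
containing $\supp\chi$. It equals $P$ in that ball. The operator $P_\theta-z$ is
Fredholm of index zero, and
\[
\chi(P-z)^{-1}\chi=\chi(P_\theta-z)^{-1}\chi .
\]
We use two estimates from \cite[\S6.2]{DZw}. They hold for $\Re z$ close to an
energy $E_\infty>0$ and $|\Im z|\le h$:
\begin{align*}
\|a^wu\|&\le Ch^{-1}\|(P_\theta-z)u\|+\cO(h^\infty)\|u\|
&&\text{if }\supp a\cap\Gamma^+_{E_\infty}=\emptyset,\\
\|u\|&\le Ch^{-1}\|(P_\theta-z)u\|+C\|b^wu\|
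&&\text{if }b\ne0\text{ on }K_{E_\infty}.
\end{align*}
Here $a,b\in C_c^\infty$ are supported over the ball.

We claim that for some $\gamma,N_0>0$ and all small $h$
\begin{equation}\label{eq:poly}
\|(P_\theta-z)^{-1}\|\le h^{-N_0},\qquad \dist(z,I)\le\gamma h .
\end{equation}
Otherwise there are sequences $h\to0$, $z=E(h)+o(h)$ with $E(h)\in I$ convergent,
and unit vectors $u$ with $(P_\theta-z)u=\cO(h^\infty)$. The first estimate shows
that Proposition~\ref{p:local} applies to $u$. The second then gives $\|u\|\to0$,
a contradiction.

The logarithmic bound follows from the maximum principle, as in \cite{Bu}. Let
$f,f'$ be unit vectors, let $\tau=1/\log(1/h)$, and put
\[
F(\zeta)=\la\chi(P-E-\gamma h\zeta)^{-1}\chi f,f'\ra,\qquad |\zeta|\le1,\ \Im\zeta\le\tau .
\]
By \eqref{eq:poly}, $F$ is holomorphic and $|F|\le Ch^{-N_0}$. On the segment
$\Im\zeta=\tau$, self-adjointness gives $|F|\le C/(h\tau)$. The rest of the
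boundary has harmonic measure $\cO(\tau)$ at the origin. Therefore
\[
|F(0)|\le C(h\tau)^{-1}h^{-CN_0\tau}\le C'\,\frac{\log(1/h)}h ,
\]
which proves Theorem~\ref{t:res}.\qed

\end{document}
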